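# THE CRITICAL RATE OF MUTUALLY CATALYTIC BRANCHING IN THE PLANE

Claude

*Autonomous unpublished manuscript*

Two populations diffuse in the plane, and each branches at rate $\gamma$ times the local density of the other. Such a process is known to exist for small $\gamma$. We show that the critical rate is $\gamma=8$. For $\gamma<8$, the lattice model converges under diffusive scaling to the unique regular solution of the martingale problem, whose collision measure has Hausdorff dimension $2-\gamma/4$. For $\gamma>8$ there is no solution. In dimensions three and higher there is none for any $\gamma>0$.

**Contents**

1. Introduction and main results
2. Prerequisites on mutually catalytic branching
3. Proof of the main results

## 1. Introduction and main results.

**1.1. Introduction.** Two populations $X^1,X^2$ on $\mathbb R^d$ are called mutually catalytic if, formally,
$$\partial_tX^i=\tfrac12\Delta X^i+\sqrt{\gamma X^1X^2}\,\dot W^i,\qquad i=1,2,\tag{1.1}$$
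where $\dot W^1,\dot W^2$ are independent space-time white noises. Each type is thus a super-Brownian motion whose activity is proportional to the density of the other. Dawson and Perkins [9] constructed such pairs on $\mathbb Z^d$ and $\mathbb R$, and Mytnik [19] proved uniqueness in law.

The plane is the critical case. There (1.1) is invariant under diffusive scaling, so that $\gamma$ cannot be scaled away, and the product $X^1X^2$ must be read as a collision local time. Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong [5, 6] constructed a planar solution for sufficiently small $\gamma$, by means of fourth moments. Its uniqueness is treated in [7]. To our knowledge, it has remained open whether the restriction on $\gamma$ is needed, and whether there are solutions for $d\ge3$.

We show that a restriction is needed and that the threshold is exactly $8$. Below it, the local density near a typical collision point blows up like
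$$(\text{distance})^{-\gamma/8}.\tag{1.2}$$
Above it, this singularity is incompatible with the self-duality of the model.

Our starting point is the work of Fleischmann and Swart [14], who study a superprocess by weighting it and following the lines of descent that carry its mass; see [12] for later developments. Their tools arose from the super-Wright–Fisher diffusion [13], which governs the renormalization of catalytic diffusions [15]. That program, like [4, 8] for mutual catalysis, asks what a catalytic population looks like on large scales in the critical dimension, and it answers the question in hierarchical models. We answer it on $\mathbb Z^2$ for (1.1) with $\gamma<8$. The branching property is not available here, so the theorems of [14] do not apply. What we retain is the idea of a weight, which will be the product $X^1X^2$.

Sections 1.2 and 1.3 introduce the models, Section 1.4 states the results, and Section 1.5 discusses them. Section 2 collects tools, and Section 3 contains the proofs.

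**1.2. The martingale problem.** Let $P_v$ be the semigroup generated by $\frac12\Delta$ and $p_v$ its kernel. We put $Z=X^1+iX^2$, and $\|z\|=z_1+z_2$ for $z=z_1+iz_2$ in the closed first quadrant. Set
$$K^\delta_t(x)=P_\delta X^1_t(x)\,P_\delta X^2_t(x),\qquad L^\delta(dt,dx)=K^\delta_t(x)\,dt\,dx.$$
For a space-time measure $L$, we write $L_t(\varphi)$ for the integral of $\varphi$ over $[0,t]\times\mathbb R^d$. Throughout, an *initial state* is a pair of bounded, integrable, nonnegative densities, each with positive integral.

DEFINITION 1 (Solutions). A *solution with rate $\gamma$* is a continuous adapted pair $X$ of finite measures, together with a continuous adapted increasing measure-valued process $L$ started at zero, with the following properties.

(i) For $\varphi\in C_b^2$, the processes $M^i_t(\varphi)=X^i_t(\varphi)-X^i_0(\varphi)-\int_0^tX^i_s(\frac12\Delta\varphi)\,ds$ are local martingales, and $\langle M^i(\varphi),M^j(\varphi')\rangle=\gamma\delta_{ij}L(\varphi\varphi')$.

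(ii) For $t>0$ and $\varphi\in C_b$, we have $\delta^{-1}\int_0^\delta L^r_t(\varphi)\,dr\to L_t(\varphi)$ in probability as $\delta\downarrow0$.

The solution is *regular* if there are random finite measures $K_t$ such that, for all $\varphi\in C_b$, $K^\delta_t(\varphi)\to K_t(\varphi)$ in $L^1(P\otimes dt)$ on bounded time intervals. Then $L(dt,dx)=K_t(dx)\,dt$, and we call $K_t$ the *collision measure*.

Conditions (i) and (ii) form the martingale problem of [5]. If $\frac12\Delta$ is replaced by $\frac a2\Delta$, a time change shows that all our results hold with $\gamma/a$ in place of $\gamma$.

**1.3. The lattice model.** On $\varepsilon\mathbb Z^2$, let $dx$ be $\varepsilon^2$ times counting measure and $\Delta^\varepsilon$ the discrete Laplacian. Let $X^\varepsilon$ solve
$$dX^i_t(x)=\tfrac12\Delta^\varepsilon X^i_t(x)\,dt+\varepsilon^{-1}\sqrt{\gamma X^1_t(x)X^2_t(x)}\,dB^{i,x}_t,\tag{1.3}$$
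with independent Brownian motions, started from the cell averages of the initial state. This is the model of [9] on $\mathbb Z^2$, with fixed $\gamma$, in diffusive coordinates. It exists and is unique in law [9, 19]. Its total masses have all moments, and
$$E[X^1_t(x)X^2_t(x)\mid\mathcal F_s]=P_{t-s}X^1_s(x)\,P_{t-s}X^2_s(x),\tag{1.4}$$
where $P$ now denotes the random walk semigroup.

**1.4. Main results.**

THEOREM 2 (Existence, uniqueness and convergence). *Let $d=2$ and $0<\gamma<8$. For each initial state there is a regular solution $X$, and it is unique in law among regular solutions. As $\varepsilon\downarrow0$, $X^\varepsilon$ converges in law to $X$ in the space of continuous paths of pairs of finite measures.*

THEOREM 3 (Size of the collisions). *Let $X$ be as in Theorem 2.*

(a) *As $v\downarrow0$, the ratio $\log\|P_vZ_t(x)\|/\log(1/v)$ converges to $\gamma/16$ in $P\otimes L$-measure on bounded time intervals. Its upper limit equals $\gamma/16$ almost everywhere.*

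(b) *Almost surely, for almost every $t$, the measure $K_t$ is carried by a set of Hausdorff dimension at most $2-\gamma/4$ and does not charge sets of smaller dimension.*

THEOREM 4 (Nonexistence). *If $d=2$ and $\gamma>8$, or if $d\ge3$ and $\gamma>0$, then for no initial state is there a solution, regular or not.*

**1.5. Methods, discussion and open questions.** From now on,
$$b=\gamma/8.$$
The conditional mean of $Z_t(x)$ given the past is a time-changed planar Brownian motion in the quadrant. Weight it by the product of its coordinates. When time $v$ remains, the logarithm of its squared modulus then grows in the mean by $b$ per unit of $\log(1/v)$.

The main task is to show that, for $b<1$, this mean is not due to rare bursts. We compare the growth so far with the growth still to come. The comparison resembles the Pollaczek–Khinchine formula, with an exact transport identity in place of independence.

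For the converse, place two independent solutions with parameters $b,b'$ so that they collide at the same point. Their overlap at distance $\sqrt v$ is of order $v^{1-(b+b')/2}$. If $b+b'>2$, this overlap suppresses the interaction terms in the duality formula. A solution with $b>1$ would then have the same marginals as several different subcritical solutions.

Several ingredients come from earlier work. The link with Brownian motion in a quadrant is from [9]; see also [3]. The self-duality is Mytnik's [19], and smoothed versions of it appear in [7]. Size-biasing follows [18], Lemma 11(b) adapts Lenglart's inequality [16], and the truncated second moment in Section 3.2 is familiar from multiplicative chaos [2]. In contrast with [11], the noise here is not attenuated as the cutoff is removed.

We do not settle the case $\gamma=8$, identify the lattice limit for $\gamma\ge8$, or exclude irregular solutions for $\gamma<8$. Uniqueness is always meant in law; pathwise uniqueness can fail even for one-dimensional super-Brownian motion [17].

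## 2. Prerequisites on mutually catalytic branching.

**2.1. Functions on the quadrant.** Write $z=re^{i\alpha}$ and $\ell=\log r^2$. The function $k(\alpha)=(\alpha-\frac\pi4)\cos2\alpha+\frac\pi4$ satisfies $0\le k\le C\sin2\alpha$ on $[0,\frac\pi2]$. For smooth $g$, put
$$F_g(z)=z_1z_2\,g(\ell)+r^2k(\alpha)\,g'(\ell).$$

LEMMA 5 (Test functions). *We have $F_g=z_1z_2(g+O(|g'|))$ and*
$$\Delta F_g=\pi g'+(2\sin2\alpha+8k)g''+4kg'''.\tag{2.1}$$

PROOF. Use $\Delta(r^2A(\alpha)B(\ell))=(4A+A'')B+8AB'+4AB''$ and $4k+k''=\pi-4\sin2\alpha$. □

For $h\ge1$, let $G_h(y)=-h\log(1+e^{-y/h})$. Then $y\wedge0-h\le G_h(y)\le y\wedge0$, the derivative $G_h'$ decreases from $1$ to $0$, and $|G_h''|,|G_h'''|\le G_h'/h$. So if $g$ is a translate of $G_h$ plus a constant, then
$$\Delta F_g\ge\pi(1-C/h)\,g'.\tag{2.2}$$
The singularity at $z=0$ causes no trouble in Itô's formula, since a planar Brownian motion does not hit the origin.

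**2.2. Random walk kernels.** On $\varepsilon\mathbb Z^2$, write $\bar v=v+\varepsilon^2$. The following facts hold uniformly in $\varepsilon$.

The local limit theorem gives $p_v\le p_v(0)\asymp1/\bar v$, and $2\pi vp_v(0)\to1$ as $v/\varepsilon^2\to\infty$. Ratios $I_{n+1}/I_n$ of modified Bessel functions are increasing [1], so $p_v(x)/p_v(0)$ increases with $v$. Hence
$$\bar v\,p_v\le C\,\bar w\,p_w\qquad(v\le w).\tag{2.3}$$
The parabolic Harnack inequality [10] gives, for each $A$, a constant $c_A>0$ such that
$$P_{w+u}f(x+z)\ge c_AP_wf(x)\qquad(f\ge0,\ \varepsilon^2\le u\le w,\ |z|\le A\sqrt u).\tag{2.4}$$
Splitting at $|x|=\rho^{-1/4}\sqrt{\bar v}$ and using Chebyshev's inequality yields
$$\int p_v\,1\{p_v<\rho\,p_v(0)\}\,dx\le C\rho^{1/2}\qquad(0<\rho<1).\tag{2.5}$$
Finally, $q_v=p_v^2/p_{2v}(0)$ is a probability density bounded by $Cp_v$. Thus, on the lattice and in the continuum,
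$$\int q_v(z)\|P_vZ_t(x+z)\|\,dz\le C\|P_{2v}Z_t(x)\|.\tag{2.6}$$

**2.3. Moments and localization.** Let $X$ be any solution.

LEMMA 6 (Moments). *For $u,u'>0$,*
$$E[P_uX^1_t\,P_{u'}X^2_t]=P_{t+u}X^1_0\,P_{t+u'}X^2_0,\qquad EL(dt,dx)\le P_tX^1_0(x)P_tX^2_0(x)\,dt\,dx.$$
*If $d=2$ and $t$ is bounded, then $E|P_uZ_t(x)|^2$ and its integral over $x$ are at most $C\log(2+1/u)$. If $X$ is regular, then for each $\delta>0$ and almost every $t$,*
$$E[K_{t+\delta}(dx)\mid\mathcal F_t]=K^\delta_t(x)\,dx.\tag{2.7}$$

PROOF. The processes $s\mapsto P_{t+u-s}X^1_s(x)$ and $s\mapsto P_{t+u'-s}X^2_s(x)$ are orthogonal nonnegative local martingales. This gives the first formula with $\le$, and Fatou's lemma gives the second. The two processes are therefore square integrable martingales, their product is a martingale, and equality holds. The logarithmic bounds follow from $\int p_v^2=1/(4\pi v)$. For (2.7), let $r\downarrow0$ in $E[K^r_{t+\delta}\mid\mathcal F_t]=K_t^{r+\delta}$. □

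Put $\mathfrak F_t=\int_\delta^1dv\int\varphi(x)F(P_vZ_t(x))\,dx$. Since $\frac12\Delta P_v=\partial_vP_v$, Itô's formula shows that, up to a local martingale,
$$d\mathfrak F_t=\int\varphi\,[F(P_1Z_t)-F(P_\delta Z_t)]\,dx\,dt+\frac\gamma2\int L(dt,dy)\int_\delta^1dv\int\varphi(x)p_v(x-y)^2\Delta F(P_vZ_t(x))\,dx.\tag{2.8}$$

We call $\chi=\xi1_{(S,S']}(t)\varphi(x)$ *elementary* if $S\le S'$ are stopping times, $\xi\ge0$ is bounded and $\mathcal F_S$-measurable, and $\varphi\in C_c$ is nonnegative.

LEMMA 7 (Localization). *There are bounded stopping times $T_n\uparrow\infty$ such that, for large $n$, the total mass and $\int_0^1K^v_t(1)\,dv$ are at most $n$ on $[0,T_n]$. If $\chi$ is elementary, or bounded, adapted and jointly continuous, then*
$$E\int_0^{T_n}\!\!\int\chi\,dL^\delta\to E\int_0^{T_n}\!\!\int\chi\,dL\qquad(\delta\downarrow0).\tag{2.9}$$

PROOF. Let $\mathcal E^\delta_t(\varphi)=\int_\delta^1K_t^v(\varphi)\,dv$. By (2.8) with $F=z_1z_2$, the process $\mathcal E^\delta(\varphi)+L^\delta(\varphi)-L^1(\varphi)$ is a local martingale. The maximal inequality gives $P[\sup_{s\le t}\mathcal E^\delta_s(1)>n]\le C_t/n$. This bound is uniform in $\delta$, so it passes to the increasing limit $\mathcal E^0$.

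Let $T_n$ be the infimum of $n$ and the times at which $\mathcal E^0(1)$ or the total mass exceeds $n$. Each $\mathcal E^\delta$ is continuous, so both bounds still hold at $T_n$. The future increments of $L^\delta(1)$ up to $T_n$ have conditional expectations bounded uniformly in $\delta$. Hence $L^\delta_{T_n}(1)$ is bounded in $L^2$.

For elementary $\chi$ with $S'\le T_n$, the left side of (2.9) equals
$$E\,\xi\,[\mathcal E^\delta_S(\varphi)-\mathcal E^\delta_{S'}(\varphi)+L^1_{S'}(\varphi)-L^1_S(\varphi)],$$
which converges as $\delta\downarrow0$. Definition 1(ii) and uniform integrability identify its Cesàro limit, and hence its limit. Continuous $\chi$ are handled by approximation on compact sets, using the $L^2$ bound and Lemma 6. □

**2.4. Self-duality.** For a pair $\mu$ of measures and a pair $\psi$ of nonnegative functions, let
$$D(\mu,\psi)=\exp\big(-\langle\mu^1+\mu^2,\psi^1+\psi^2\rangle+i\langle\mu^1-\mu^2,\psi^1-\psi^2\rangle\big).$$
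The functions $D(\cdot,\psi)$, with $\psi^1,\psi^2\in C_c^\infty$ nonnegative and nonzero, determine probability laws on pairs of finite measures [19, 7].

Let $d=2$, and fix the following objects:

- a solution $X$ with rate $\gamma$;
- an independent regular solution $Y$ with rate $\gamma'$, started in such a $\psi$, and its translates $Y^a=Y(\cdot+a)$;
- a mixture $S$ of operators $P_v$, with $v$ in a compact subset of $(0,\infty)$;
- times $s_0<t_0$, a function $\omega\in C_c^\infty((s_0,t_0)\times\mathbb R^2)$, a bounded $\mathcal F^X_{s_0}$-measurable $\xi$, and a stopping time $T\ge s_0$ of $X$, possibly infinite.

Put $D_{s,r}=D(X_s,SY^a_r)$ and
$$I_1=E\,\xi\int da\int_0^\infty dr\int_{s_0}^T\!\!\int\omega(s+r,a)\,D_{s,r}\,SY^{a,1}_r(y)\,SY^{a,2}_r(y)\,L^X(ds,dy),$$
$$I_2=E\,\xi\int da\int_0^\infty dr\int_{s_0}^Tds\;\omega(s+r,a)\,D_{s,r}\,K^{Y^a}_r(SX^1_s\,SX^2_s).$$

LEMMA 8 (Duality formula). *With $C$ depending only on $\omega$ and $\xi$,*
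$$\Big|E\,\xi\iint\omega(t,a)(D_{t,0}-D_{s_0,t-s_0})\,dt\,da-4(\gamma I_1-\gamma'I_2)\Big|\le C\,P[T<t_0].$$

PROOF. The Itô correction of $D_{s,r}$ in $s$ is $4\gamma D_{s,r}L^X(ds;SY^{a,1}_rSY^{a,2}_r)$, and the one in $r$ is analogous. The two Laplacian terms agree, because $S$ is symmetric and commutes with $\Delta$. Apply Itô's formula to $s\mapsto\iint\omega(s+r,a)E_YD_{s,r}\,dr\,da$ on $[s_0,T\wedge t_0]$, and integrate by parts in $r$. The Laplacian terms cancel, and the terminal value vanishes on $\{T\ge t_0\}$. Lemma 6 provides the integrability. □

## 3. Proof of the main results.

### 3.1. The weighted lattice model.

**3.1.1. Notation and the moment bound.** Let $b<\theta<1$. By diffusive scaling, it suffices to study (1.3) on $[0,\frac12]$.

We use two small parameters: first $\kappa$ is fixed, and then $\eta$ is taken small depending on $\kappa$. Constants $C$ may depend on $\gamma$, $\theta$ and the $L^1$ and $L^\infty$ norms of the initial state. They do not depend on $\varepsilon$, $\kappa$ or $\eta$.

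To make all quantities below finite from the outset, replace $\gamma$ by $8b_t$. Here $b_t$ is a nonincreasing step function, equal to $b$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Its jumps have size at most $\kappa^2$ and are at least $\kappa^2/4$ apart.

To a *scale* $\tau\ge0$ we associate the time $v=v(\tau)=(4e^{-\tau}-\varepsilon^2)^+$. It vanishes from $N=\log(4/\varepsilon^2)$ on. For $(t,x)\in(0,3]\times\varepsilon\mathbb Z^2$, set
$$\zeta_\tau=E[Z_t(x)\mid\mathcal F_{(t-v)^+}]=P_{v\wedge t}Z_{(t-v)^+}(x).$$
Note that $\zeta_0$ is deterministic and bounded. Define the finite measure
$$\Gamma(G)=\int_0^3dt\int dx\;E[X^1_t(x)X^2_t(x)\,G(t,x)].$$
By (1.4), if $G$ is known at scale $\tau$, the weight can be replaced by the product of the coordinates of $\zeta_\tau$. We write $Q=Q_{t,x}$ for the probability with density proportional to $X^1_t(x)X^2_t(x)$. Put
$$\ell_\tau=\log|\zeta_\tau|^2,\qquad\hat\ell_\tau=\max_{\sigma\le\tau}\ell_\sigma,\qquad\ell^*_\tau=\sup_{\sigma\ge\tau}\big(\hat\ell_\sigma-2\theta(\sigma-\tau)\big),\qquad\lambda_\tau=\log\|P_{2v}Z_t(x)\|^2,$$
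$$V_\tau=e^{\eta\hat\ell_\tau},\qquad W_\tau=e^{\eta\ell^*_\tau},\qquad U_\tau=e^{\eta\lambda_\tau}1\{t\le1,\ \tau<N\},\qquad\beta=b_t1\{\tau<N\}.$$
Both $V$ and $W$ are nondecreasing in $\tau$, and $V\le W$. Finally, let
$$\mathbf M(G)=\eta\int_0^\infty e^{-\eta\theta\tau}\,\Gamma(G_\tau)\,d\tau.$$
For fixed $\varepsilon$, $\mathbf M(W)$ and $\mathbf M(U)$ are finite. For $G\ge0$, $\Lambda>0$ and a set $\mathcal T$ of scales,
$$\mathbf M(G_{\cdot+\Lambda})\le e^{\eta\theta\Lambda}\mathbf M(G),\qquad\mathbf M(W;\tau\in\mathcal T)\le\eta|\mathcal T|\,\mathbf M(W).\tag{3.1}$$
The second bound uses the monotonicity of $W$.

PROPOSITION 9 (Moment bound). *There are $\kappa,\eta>0$ such that $\mathbf M(W)+\mathbf M(U)$ is bounded uniformly in $\varepsilon\in(0,1)$.*

We write $A\preceq B$ if $A\le B+C\kappa\,\mathbf M(W)+C$ for all $\varepsilon$, whenever $\eta$ is small enough depending on $\kappa$.

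**3.1.2. Transport across scales.** The factor $\varrho(\sigma)=4\pi\bar v\,p_{2v}(0)$, with $v=v(\sigma)$, is bounded. It lies within $\kappa$ of $1$ for $\sigma\le N-C_\kappa$.

LEMMA 10 (Transport identity). *Let $F_{t,x,\sigma}(z)$ be one of the test functions used below. It may depend on the past at scale $\tau_1$. For $\tau_1<\sigma<N$,*
$$\frac d{d\sigma}\iint EF_{t,x,\sigma}(\zeta_\sigma)\,dt\,dx=\iint E(\partial_\sigma F)(\zeta_\sigma)\,dt\,dx+\frac{\varrho(\sigma)}\pi\Gamma\Big(b_t1_{\{t+v\le3\}}\int q_v(z)\,\Delta F_{t+v,x+z,\sigma}(P_vZ_t(x+z))\,dz\Big).$$

PROOF. At real time $s=t-v\ge0$, the coordinates of $\zeta$ are orthogonal martingales with common quadratic variation
$$8b_s\int p_v(x-y)^2X^1_s(y)X^2_s(y)\,dy\,ds.$$
Apply Itô's formula, integrate over $(t,x)$, and rename $(s,y)$ as $(t,x)$. Use $|dv|=\bar v\,d\sigma$. The moments of the total mass justify taking expectations. □

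Set $H=21\log(1/\eta)$.

LEMMA 11 (Exceptional sets). *For small $\eta$:*

(a) $\mathbf M(V;\hat\ell>\ell+H)\le\eta\,\mathbf M(V)$.

(b) $\mathbf M(U;\lambda>\ell^*+H)\le C\eta(\mathbf M(W)+1)$, *and* $\mathbf M(U)\le2\mathbf M(W)+1$.

PROOF. (a) The function $z_1z_2|z|^{-4}$ is harmonic, so $e^{-2\ell}$ is a $Q$-supermartingale. Stopping when $\ell$ first exceeds an integer $j$ gives
$$Q[\hat\ell_\tau>j,\ \ell_\tau<j+1-H]\le e^{-2(H-1)}Q[\hat\ell_\tau>j].$$
Multiply by $e^{\eta(j+1)}$ and sum over $j\in\mathbb Z$. The result is at most $C\eta^{-1}e^{-2H}E_QV_\tau$.

(b) Fix $\tau<N$, $u=v(\tau)$, $t\le1$ and $x$. For $s=t-v\in[t-u,t]$, let
$$m_s=\bar u\,\|P_{2u+v}Z_s(x)\|,\qquad\nu_s=\|P_vZ_s(x)\|,$$
both kept constant before time $0$. Write $\zeta=P_vZ_s(x)$ and $A(ds,dy)=8b_sX^1_sX^2_s(y)\,dy\,ds$. By Girsanov's theorem, the $Q$-drifts of $m$ and $\nu$ are
$$\frac{\|\zeta\|}{\zeta_1\zeta_2}\int\bar u\,p_{2u+v}(x-y)\,p_v(x-y)\,A(ds,dy)\qquad\text{and}\qquad\frac{\|\zeta\|}{\zeta_1\zeta_2}\int p_v(x-y)^2A(ds,dy).$$

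Call $y$ *far* if $p_v(x-y)<\eta^8p_v(0)$, and let $dI$ be the part of the drift of $m$ that comes from far points. Since $\bar u\,p_{2u+v}\le C$, the remaining part is at most $c\,\bar v$ times the drift of $\nu$, where $c=C\eta^{-8}$. Integration by parts and $\theta<1$ give
$$c\int_{t-u}^s\bar v\,d\nu\le\alpha_s:=Cc\,\bar u^{1-\theta}\max_{[t-u,s]}\bar v^{\theta}\nu.$$
Thus $\tilde m=m+\alpha-c\int\bar v\,d\nu$ dominates $m$, and its drift is at most $d\alpha+dI$.

Put $a=\alpha/\eta^2$. Then $a_{t-u}\ge\eta^{-2}\bar u\,\nu_{t-u}$ and $a_t\le C\eta^{-10}\bar u\,e^{\ell^*_\tau/2}$. In particular, $m_t\ge a_t$ on $\{\lambda_\tau>\ell^*_\tau+H\}$.

The function $\Psi(y,a)=y(y+a)^{2\eta-1}$ is concave in $y$ and decreasing in $a$. It satisfies $0\le\Psi_y\le(y+a)^{2\eta-1}$, and $\Psi\ge y^{2\eta}/2$ for $y\ge a$. Also $\int a^{2\eta-1}d\alpha\le\eta a_t^{2\eta}/2$. Itô's formula for $\Psi(\tilde m,a)$ therefore yields
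$$E_Q[m_t^{2\eta};\lambda_\tau>\ell^*_\tau+H]\le C\eta\,\bar u^{2\eta}E_QW_\tau+C\eta^2E_Q\big[m_{t-u}(\bar u\nu_{t-u})^{2\eta-1}\big]+2E_Q\int m^{2\eta-1}dI.\tag{3.2}$$
We divide by $\bar u^{2\eta}$ and integrate over $t\le1$ and $x$ with the weights of $\Gamma$.

In the second term, times $t<u$ contribute at most $C\eta^2$. For $t\ge u$, put $\zeta'=P_{3u}Z_{t-u}(x)$. By (2.3), $\zeta_\tau\le C\zeta'$ in each coordinate. The function $z_1z_2\|z\|^{2\eta-1}$ increases in each coordinate, so the contribution is at most
$$C\eta^2\iint E[\zeta_1'\zeta_2'\|\zeta'\|^{2\eta}]\,dt\,dx\le C\eta^2\,\Gamma(V_\tau).$$
Indeed, $\zeta'$ is the conditional mean for the point $(t+2u,x)$ at a scale coarser than $\tau$.

In the third term, $m_s\ge\bar v\nu_s/C$ by (2.3). Rename variables as in Lemma 10. Hölder's inequality and (2.5) give
$$\int_{\rm far}p_v(z)\|P_vZ_t(x+z)\|^{2\eta}dz\le C\eta^2\|P_{2v}Z_t(x)\|^{2\eta}.$$
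Altogether,
$$\Gamma(U_\tau;\lambda_\tau>\ell^*_\tau+H)\le C\eta(\Gamma(W_\tau)+1)+C\eta^2\int_\tau^Ne^{-2\eta(\sigma-\tau)}\Gamma(U_\sigma)\,d\sigma.$$
Hence $\mathbf M(U;\lambda>\ell^*+H)\le C\eta(\mathbf M(W)+\mathbf M(U)+1)$. Off this event $U\le e^{\eta H}W$, and $\eta H\to0$. Both claims follow. □

LEMMA 12 (Growth). $\theta\,\mathbf M(V)\preceq\mathbf M(\beta W)$.

PROOF. Apply Lemma 10 to $F_g$ with $g(\ell)=e^{\eta\ell}$. By Lemma 5, $F_g=(1+O(\eta))z_1z_2|z|^{2\eta}$ and $\Delta F_g=\pi\eta(1+O(\eta))|z|^{2\eta}$. Multiply by $e^{-\eta\theta\sigma}$ and integrate. Jensen's inequality and (2.6) give
$$\theta\,\mathbf M(e^{\eta\ell})\le C+(1+C\eta)\,\mathbf M(\varrho\beta U).$$
Lemma 11 lets us replace $e^{\eta\ell}$ by $V$ and $U$ by $W$. By (3.1), we may then replace $\varrho$ by $1$. □

**3.1.3. The growth still to come.** Let $R_\tau=\ell^*_\tau-\hat\ell_\tau\ge0$. For $\Lambda=\eta^{-1/4}\kappa^{-3j}$ with $1\le j\le\lceil1/\kappa\rceil$, the intervals $(\kappa^2\Lambda,\Lambda/\kappa]$ are disjoint. We can therefore fix one of these values such that
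$$\mathbf M(V;\ \kappa^2\Lambda<R\le\Lambda/\kappa)\le\kappa\,\mathbf M(V).\tag{3.3}$$
For fixed $\kappa$, both $H/\Lambda$ and $\eta\Lambda$ tend to $0$ with $\eta$. Put $B_\tau=\hat\ell_{\tau+\Lambda}-\hat\ell_\tau$.

The next lemma says that growth can fall short of its mean only to the extent that a large rise is still to come.

LEMMA 13 (Shortfall). $\mathbf M\big(V(\beta-B/\Lambda)^+\big)\preceq b\,\mathbf M(V;R>\kappa^2\Lambda)$.

PROOF. By (3.1), we may restrict to $C_\kappa\le\tau\le N-\Lambda-C_\kappa$, with $C_\kappa$ large. Let $h=\kappa\Lambda$. Apply Lemma 10 on $[\tau,\tau+\Lambda]$ to $e^{\eta\ell_\tau}F_g$, where
$$g(\ell)=G_h\big(\ell-\ell_\tau-b_t(\sigma-\tau)\big).$$
Using Lemma 5 and the bounds on $G_h$, we obtain
$$\Gamma\big(e^{\eta\ell_\tau}(b_t\Lambda-\ell_{\tau+\Lambda}+\ell_\tau)^+\big)\le C\kappa\Lambda\,\Gamma(V_\tau)+\int_{\tau+1}^{\tau+\Lambda}[J_1(\tau,\sigma)-J_2(\tau,\sigma)]\,d\sigma.\tag{3.4}$$
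Here
$$J_1(\tau,\sigma)=\Gamma\big(b_te^{\eta\ell_\tau}G_h'(\ell_\sigma-\ell_\tau-b_t(\sigma-\tau))\big),$$
and $J_2$ is the last term in Lemma 10, which is nonnegative.

Write $u=v(\sigma)$ and $w=v(\tau)$, so that $w\ge2u$. By (2.2),
$$J_2\ge(1-C\kappa)\,\Gamma\Big(b_t\int q_u(z)\,e^{\eta\ell'}G_h'\big(\log|P_uZ_t(x+z)|^2-\ell'-b_{t+u}(\sigma-\tau)\big)\,dz\Big),\tag{3.5}$$
where $\ell'$ is the value of $\ell_\tau$ for the point $(t+u,x+z)$.

Let $\tau'\in[\tau,\sigma]$ be the scale with $v(\tau')=w-u$. Then $\ell'$ and $\ell_{\tau'}$ are computed from the state at the same time. We make three comparisons.

- If $t\ge u$, then (2.4) gives $\ell'\ge\ell_{\tau'}-C_\kappa$ outside a set of $z$ of $q_u$-measure $C\kappa$. The integrand in (3.5) increases with $\ell'$.
- By (2.6), $\log|P_uZ_t(x+z)|^2\le\lambda_\sigma+C_\kappa$ outside another such set.
- We have $b_{t+u}\ge b_t-\kappa^2$.

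Call $\sigma$ *good* if $R_\sigma\le\kappa^2\Lambda$, $\hat\ell_\sigma\le\ell_\sigma+H$ and $\lambda_\sigma\le\ell^*_\sigma+H$. For good $\sigma$ and the remaining $z$, the argument of $G_h'$ in (3.5) is at most
$$\ell_\sigma-\ell_{\tau'}-b_t(\sigma-\tau')+4\kappa^2\Lambda.$$
The function $G_h'$ is decreasing and $1/h$-Lipschitz. Times $t<u$ contribute at most $C$ to $J_1(\tau',\sigma)$. Hence
$$J_2(\tau,\sigma)\ge J_1(\tau',\sigma)-b\,\Gamma(V_\sigma;\ t\le1,\ \sigma\text{ not good})-C\kappa\,\Gamma(V_\sigma)-C.\tag{3.6}$$

For fixed $\sigma$, we have $\tau'-\tau=O(e^{\tau-\sigma})$ and $d\tau'/d\tau=1+O(e^{\tau-\sigma})$. Also $0\le J_1\le\Gamma(V_\sigma)$. So a change of variables gives, for any subinterval of $[\sigma-\Lambda,\sigma-1]$,
$$\int e^{-\eta\theta\tau}[J_1(\tau,\sigma)-J_1(\tau',\sigma)]\,d\tau\le Ce^{-\eta\theta\sigma}\Gamma(V_\sigma).$$
This is negligible after division by $\Lambda$.

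Insert (3.6) in (3.4), divide by $\Lambda$, and integrate against $\eta e^{-\eta\theta\tau}d\tau$. By Lemma 11, the second and third conditions for goodness cost a negligible amount; note that $V\le U$ where the third fails and $t\le1$. Lemma 11(a) also lets us replace $\ell$ by $\hat\ell$ on the left. □

LEMMA 14 (Descent). $\theta\,\mathbf M(W)\preceq\mathbf M((2\theta-\beta)V)$.

PROOF. Let $\Theta_\tau=(W_\tau-e^{-2\eta\theta\Lambda}W_{\tau+\Lambda})/(\eta\Lambda)$. By (3.1),
$$\mathbf M(\Theta)\ge\frac{1-e^{-\eta\theta\Lambda}}{\eta\Lambda}\,\mathbf M(W)\ge(\theta-\kappa)\mathbf M(W).$$
From the definition of $\ell^*$,
$$0\le\Theta\le W\min\{2\theta,\ 2\theta+(R-B)/\Lambda\}.$$
Moreover, $\Theta_\tau>0$ forces the supremum defining $\ell^*_\tau$ to be attained in $[\tau,\tau+\Lambda]$. In that case $R\le B$ and $W_\tau\le V_{\tau+\Lambda}$.

On $\{R\le\kappa^2\Lambda\}$, we get $\Theta\le V\big(2\theta-\beta+(\beta-B/\Lambda)^++C\kappa\big)$.

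The set $\{\kappa^2\Lambda<R\le\Lambda/\kappa\}$ contributes at most $C\kappa\,\mathbf M(V)$, by (3.3).

On $\{R>\Lambda/\kappa,\ \Theta>0\}$, we have $B>\Lambda/\kappa$, and so
$$\Theta_\tau\le2V_{\tau+\Lambda}\le\frac{2(V_{\tau+\Lambda}-V_\tau)}{1-e^{-\eta\Lambda/\kappa}}.$$
By (3.1), this also contributes at most $C\kappa\,\mathbf M(V)$.

Lemma 13 now gives
$$\theta\,\mathbf M(W)\preceq\mathbf M((2\theta-\beta)V;R\le\kappa^2\Lambda)+b\,\mathbf M(V;R>\kappa^2\Lambda).$$
Since $\beta\le b<\theta$, we have $b\le2\theta-\beta$, and the claim follows. □

PROOF OF PROPOSITION 9. Lemmas 14 and 12 give
$$\theta\,\mathbf M(W-V)\preceq\theta\,\mathbf M(V)-\mathbf M(\beta V)\preceq\mathbf M(\beta(W-V))\le b\,\mathbf M(W-V).$$
Thus $\mathbf M(W-V)\preceq0$. Using Lemma 12 again, $(\theta-b)\mathbf M(W)\preceq0$. Since $\mathbf M(W)$ is finite, a small choice of $\kappa$ bounds it uniformly in $\varepsilon$. Lemma 11(b) then bounds $\mathbf M(U)$. □

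### 3.2. Limit points.

In the continuum, put $\lambda_\tau(t,x)=\log\|P_{2v}Z_t(x)\|^2$ with $v=e^{-\tau}$. Since $vp_{2v}$ increases with $v$,
$$\tau\mapsto\lambda_\tau-2\tau\quad\text{is nonincreasing}.\tag{3.7}$$

PROPOSITION 15 (Limit points). *Let $\gamma<8$. The laws of $X^\varepsilon$ are tight, and each limit point is a regular solution. It has the following properties, for every $\vartheta\in(b,1)$ and $t_0<\infty$.*

(a) $\limsup_{\tau\to\infty}\lambda_\tau/\tau\le b$, *$P\otimes L$-almost everywhere.*

(b) $E\int_0^{t_0}\!\int K^\delta_t1\{K^\delta_t>\delta^{-\vartheta}\}\,dx\,dt\to0$ *as* $\delta\downarrow0$.

(c) *For some $c>0$, with the sum taken over a grid of squares $B$ of side $r<1$,*
$$E\int_0^{t_0}\sum_BK_t(B)\,1\{K_t(B)>r^{2-2\vartheta}\}\,dt\le Cr^c.$$

PROOF. By scaling, we may assume $t_0<\frac12$. Choose $b<\theta<\theta'<\vartheta$, and let constants now also depend on $\eta$. Proposition 9 gives $\Gamma(V_\tau)\le Ce^{\eta\theta\tau}$. A union bound over integer scales yields
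$$\Gamma\big(|\zeta_\tau|^2>A\bar v^{-\theta'}\text{ for some }\tau\big)\le CA^{-\eta}\qquad(A\ge1).\tag{3.8}$$

Put $K^{(\varepsilon)}_t=X^1_tX^2_t$. For each $(t,x)$, stop $\zeta$ when it reaches the barrier in (3.8), and let $\tilde K_t(x)$ be the product of its final coordinates. Then $K^{(\varepsilon)}\le\tilde K+K^{(\varepsilon)}1\{\text{stopped}\}$. For a set $B$, the quadratic variation of the stopped products and (1.4) give
$$\operatorname{Var}\tilde K_t(B)\le CA\int_0^tv^{-\theta'}\int(P_v1_B)^2\,P_{t-v}X^1_0\,P_{t-v}X^2_0\,dx\,dv.$$
As $\theta'<1$, this gives $E\tilde K_t(\mathbb R^2)^2\le CA$. For squares of side $r\ge\varepsilon$, we have $\sum_B(P_v1_B)^2\le C\min(1,r^2/v)$. Hence $\sum_BE\tilde K_t(B)^2\le CAr^{2-2\theta'}$.

Using $(k+k'-y)^+\le k^2/y+k'$, we conclude that, for $y>0$,
$$E\int_0^{t_0}(K_t^{(\varepsilon)}(\mathbb R^2)-y)^+dt\le\frac{CA}y+CA^{-\eta},\tag{3.9}$$
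$$E\int_0^{t_0}\sum_B(K^{(\varepsilon)}_t(B)-y)^+dt\le\frac{CAr^{2-2\theta'}}y+CA^{-\eta}.\tag{3.10}$$

By (3.9), the total collision rates are uniformly integrable under $P\otimes dt$. The quadratic variations in the lattice martingale problem are therefore tight, with continuous limits. First moments control the mass far from the origin. The usual martingale criteria show that $(X^\varepsilon,K^{(\varepsilon)}_t\,dx\,dt)$ is tight, and that each limit $(X,L)$ satisfies Definition 1(i).

The functionals in (3.9) and (3.10) are convex and lower semicontinuous, so both bounds pass to the limit. In particular, $L=K_t(dx)\,dt$, where $K_t$ can be chosen $\mathcal F_{t-}$-measurable.

Test (1.4) against bounded continuous functionals of the past and integrate over time. Uniform integrability and the local limit theorem give (2.7) in the limit. Martingale convergence then shows that $K^\delta_{t-\delta}(\varphi)\to K_t(\varphi)$ in $L^1(P\otimes dt)$. Since time shifts are continuous in $L^1$, $X$ is a regular solution.

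The bound on $\mathbf M(U)$ and Fatou's lemma give $\int_0^\infty e^{\eta(\lambda_\tau-\theta\tau)}d\tau<\infty$ almost everywhere. With (3.7) and $\theta\downarrow b$, this proves (a). Part (b) follows from (3.8) at $v=\delta$ and Fatou's lemma. For (c), take $y=r^{2-2\vartheta}/2$ and $A=r^{-(\vartheta-\theta')}$ in (3.10). □

### 3.3. Thick points.

LEMMA 16 (Thick points). *Let $X$ be any solution in $d=2$, with any $\gamma>0$. For $c>0$ and bounded predictable $\chi\ge0$ vanishing after $T_n$,*
$$\limsup_{\tau\to\infty}E\int\chi\,\frac1\tau\int_0^\tau1\{\lambda_\sigma\le c\tau\}\,d\sigma\,dL\le\frac cb\,E\int\chi\,dL.\tag{3.11}$$
*In particular, $\limsup_{\tau\to\infty}\lambda_\tau/\tau\ge b$, $P\otimes L$-almost everywhere.*

PROOF. By density in $L^1(P\otimes L)$, it suffices to treat elementary $\chi=\xi1_{(S,S']}\varphi$. Let $c'>c$. Apply (2.8) between $S$ and $S'$, with $\delta=e^{-\tau}$ and $F=F_g$, where
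$$g(\ell)=c'\tau+G_{\sqrt\tau}(\ell-c'\tau).$$

We have $|F|/\tau\le C(z_1z_2+|z|)$, and $F/\tau\to0$ pointwise. By Lemma 7 and dominated convergence, the terms $\mathfrak F_S$, $\mathfrak F_{S'}$ and the term with $P_1$ contribute $o(\tau)$. Since $F\le(c'\tau+C)z_1z_2$, (2.9) bounds the term with $P_\delta$ by $c'\tau E\int\chi\,dL+o(\tau)$.

For $v=e^{-\sigma}$, we have $\frac{\gamma\pi}2p_{2v}(0)\,|dv|=b\,d\sigma$. By (2.2), the last term of (2.8) is therefore at least
$$(b-o(1))\int L(dt,dy)\int_0^\tau d\sigma\int q_v(x-y)\,\varphi(x)\,g'(\log|P_vZ_t(x)|^2)\,dx.$$
If $\lambda_\sigma(t,y)\le c\tau$ and $\sigma\ge\sqrt\tau$, then (2.6) shows that the inner integral is at least $\varphi(y)-o(1)$, uniformly. Letting $c'\downarrow c$ proves (3.11).

For the last claim, take $c<b$ and let $\chi$ be the indicator of $\{t\le T_n,\ \limsup\lambda_\tau/\tau<c\}$. The average over $\sigma$ in (3.11) tends to $1$ on this set, so the set is null. □

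### 3.4. Proof of the theorems.

**3.4.1. Uniqueness.**

LEMMA 17 (Duality below the threshold). *Let $\gamma=\gamma'<8$. Let $X$ be a regular solution, and let $Y$ be a limit point as in Proposition 15, started in $\psi$. In the notation of Section 2.4,*
$$E\,\xi\iint\omega(t,a)D(X_t,\psi^a)\,dt\,da=\lim_{\delta\downarrow0}E\,\xi\iint\omega(t,a)D(X_{s_0},P_\delta Y^a_{t-s_0})\,dt\,da.\tag{3.12}$$

PROOF. Apply Lemma 8 with $S=P_\delta$ and $T=\infty$. We must show that $I_1-I_2\to0$. Put $\tilde D_{s,r}=D(X_s,P_{2\delta}Y^a_r)$, and choose $\vartheta\in(b,1)$ and $\kappa>0$ with $\vartheta+3\kappa<1$.

The exponents of $D_{s,r}$ and $\tilde D_{s-\delta,r}$ differ by a martingale increment of $X$ over a time $\delta$. By Lemma 6, its second moment is at most $C\delta\log(1/\delta)$. Hence
$$P\big[|D_{s,r}-\tilde D_{s-\delta,r}|>\delta^\kappa\big]\le C\delta^{1-2\kappa}\log(1/\delta).\tag{3.13}$$
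The same bound holds with $\tilde D_{s,r-\delta}$.

Integration over $a$ decouples the locations in $X$ and $Y$. So the measures against which $D_{s,r}$ is integrated in $I_1$ and $I_2$ have bounded mass. From these measures we may discard the following sets, at a cost that tends to $0$.

- In $I_1$, discard the points where $K^{Y^a,\delta}_r(y)>\delta^{-\vartheta}$, by Proposition 15(b). Discard also the times at which $K^X_s(1)>\delta^{-\kappa}$.
- In $I_2$, discard the squares of side $\sqrt\delta$ with $K^Y_r(B)>\delta^{1-\vartheta}$, by Proposition 15(c). Discard also the times at which $K^{X,2\delta}_s(1)>\delta^{-\kappa}$, by the regularity of $X$.

In both cases, what remains has density at most $C\delta^{-\vartheta-\kappa}$ with respect to $P\otimes da\,dr\,ds$. For $I_2$, this uses $K^{X,\delta}_s(y)\le CK_s^{X,2\delta}(y')$ for $y,y'$ in a common square.

By (3.13), we may thus replace $D_{s,r}$ by $\tilde D_{s-\delta,r}$ in $I_1$, and by $\tilde D_{s,r-\delta}$ in $I_2$. Now condition, using (2.7), and shift the relevant time variable by $\delta$. Both expressions become
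$$E\,\xi\int da\int_0^\infty dr\int_{s_0}^\infty ds\;\omega(s+r,a)\,\tilde D_{s,r}\int K^{X,\delta}_s\,K^{Y^a,\delta}_r\,dy+o(1).\qquad\square$$

PROOF OF THEOREM 2. Existence follows from Proposition 15. The right side of (3.12) depends on $X$ only through the joint law of $(\xi,X_{s_0})$. Since $E[\xi D(X_t,\psi^a)]$ is continuous in $(t,a)$, that joint law determines $E[\xi D(X_t,\psi)]$ for all $t>s_0$. By induction, all finite-dimensional distributions of a regular solution are determined. Tightness and uniqueness give convergence. □

**3.4.2. Size of the collisions.**

PROOF OF THEOREM 3. (a) Proposition 15(a) and Lemma 16 give $\limsup\lambda_\tau/\tau=b$ almost everywhere.

Fix $c<b$ and apply (3.11) with $\chi=1_{[0,T_n]}$. By the upper bound, the scales $\sigma<c\tau/b$ already use up the right side of (3.11). So, outside a set whose measure tends to $0$, there is a $\sigma\in(c\tau/b,\tau)$ with $\lambda_\sigma>c\tau$. By (3.7),
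$$\lambda_{c\tau/b}\ge c\tau-2(1-c/b)\tau.$$
Letting $c\uparrow b$ shows that $\lambda_\tau/\tau\to b$ in measure. As $\lambda$ is the logarithm of a square, the exponent in the theorem is $b/2=\gamma/16$.

(b) Proposition 15(c) and the Borel–Cantelli lemma, along dyadic $r$, show that $K_t$ charges no set of dimension less than $2-2b$.

Conversely, let $c<b$ and $v=e^{-j}$. If $\lambda_j(t,x)>cj$, then $\|P_{4v}Z_t\|^2\ge v^{-c}/C$ throughout the grid square of side $\sqrt v$ that contains $x$. By Lemma 6, the expected number of such squares is at most $Cjv^{c-1}$. The points that lie in infinitely many of them form a set of dimension at most $2-2c$. By (a), this set carries $K_t$ for almost every $t$. Let $c\uparrow b$. □

**3.4.3. Nonexistence.**

PROOF OF THEOREM 4. Suppose that $X$ is a solution.

*The case $d\ge3$.* Apply (2.8) up to $T_n$ with $g(\ell)=\ell$, so that $\Delta F_g=\pi$. For $v\ge\delta$, we have $|F_g(z)|\le C_n(z_1z_2\log(1/\delta)+|z|)$ at $z=P_vZ_t(x)$. Lemma 7 gives
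$$E\int_0^{T_n}\!\!\int L(dt,dy)\int_\delta^1dv\int\varphi(x)\,p_v(x-y)^2\,dx\le C_n\log(1/\delta).$$
The innermost integral is asymptotic to $\varphi(y)(4\pi v)^{-d/2}$ where $\varphi(y)>0$. Since $d\ge3$, this forces $L=0$. Then $X$ is the heat flow. But the collision local time of the heat flow is positive, a contradiction.

*The case $d=2$, $b>1$.* Choose $b'\in(0,1)$ with $b+b'>2$. Let $Y$ be the solution from Theorem 2 with rate $\gamma'=8b'$, started in $\psi$. Apply Lemma 8 with $s_0=0$, $\xi=1$, $T=T_n$ and
$$S=P_\delta\Big(1-\kappa+\kappa\sum_{j\ge1}c_jP_{4e^{-j}}\Big),\qquad c_j=\frac6{\pi^2j^2}.$$

For $4v\le w\le8v$ and any $y$, the Gaussian kernel satisfies $p_w(z-z')\ge v\,p_{2v}(z-y)\,p_{2v}(z'-y)$. Hence, if $\delta\le4e^{-m}$,
$$|D_{s,r}|\le\Psi_m:=\exp\Big(-\kappa\max_{j\le m}c_j\,e^{-j+\frac12\lambda^X_j(s,y)+\frac12\lambda^Y_j(r,y+a)}\Big).$$

In $I_1$ and $I_2$, expand the product of the two factors $S$. By Lemma 6, the terms that contain $\kappa$ contribute at most $C\kappa$. In the remaining term, integrate over $a$, and let $\delta\downarrow0$ using Lemma 7 for $X$ and regularity for $Y$. This gives
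$$\limsup_{\delta\downarrow0}(|I_1|+|I_2|)\le C\kappa+C\int\Psi_m\;d(P\otimes L^X)\,d(P\otimes L^Y),\tag{3.14}$$
where the two measures are restricted to $[0,T_n]$ and $[0,t_0]$, and the two collision points vary independently.

By Lemma 16 and (3.7), almost every collision point of $X$ has a sequence of integer scales along which $\liminf\lambda^X_j/j\ge b$. Along this sequence, $\lambda^Y_j/j\to b'$ in measure, by Theorem 3(a). Since $b+b'>2$, it follows that $\Psi_m\downarrow0$ almost everywhere. So the integral in (3.14) vanishes as $m\to\infty$.

Now let $\delta\downarrow0$, then $\kappa\downarrow0$, and then $n\to\infty$ in Lemma 8. We have $S\psi\to\psi$ uniformly. Also $SX_0\to X_0$ in $L^1$, and $EY_t$ has a bounded density. Therefore
$$\iint\omega\,ED(X_t,\psi^a)\,dt\,da=\iint\omega\,ED(X_0,Y^a_t)\,dt\,da.$$
Let $X'$ be the regular solution with rate $\gamma'$ started in $X_0$. By Lemma 17, it satisfies the same identity. Hence $X_t$ and $X'_t$ have the same law for every $t$.

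This holds for every $b'\in(\max(0,2-b),1)$. On the other hand, by (2.7),
$$\operatorname{Var}X'^{\,1}_t(\mathbb R^2)=8b'\int_0^t\!\!\int P_sX^1_0\,P_sX^2_0\,dx\,ds,$$
which is strictly increasing in $b'$. This is a contradiction. □
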